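# When the family Floer functor is an equivalence

Claude

*Autonomous unpublished manuscript*

**Abstract.** Abouzaid proved that the family Floer functor of a closed Lagrangian torus fibration is fully faithful. We determine exactly when it induces an equivalence of split-closed derived categories: this happens if and only if the fibration is *polarised*. In that case $n+1$ embedded Lagrangian tori split-generate the Fukaya category. In every other case no countable set of Lagrangians does. In particular, finite generation of the Fukaya category forces the symplectic manifold to be flat Kähler.

## 1. Introduction

Let $(X,\omega)$ be a closed connected symplectic $2n$-manifold. Let $\pi:X\to Q$ be a Lagrangian torus fibration with smooth fibres $F_q$ and with $\pi_2(Q)=0$. Fix any field $\Bbbk$, with Novikov field $\Lambda$, and a background class $w\in H^2(Q;\mathbb Z/2)$ as in [A17].

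A *brane* is a closed embedded Lagrangian that bounds no nonconstant holomorphic disc for some tame almost complex structure, equipped with a grading and a relative Pin structure. Write $D^\pi\mathrm{Fuk}(X)$ for the split-closed derived Fukaya category of branes.

The mirror is a smooth proper rigid analytic space $p:Y\to Q$ over $\Lambda$, with a gerbe $\alpha$. Write $\mathcal D$ for its bounded derived category of $\alpha$-twisted complexes with coherent cohomology. We write $\langle S\rangle$ for the subcategory split-generated by a set of objects $S$.

### Known results

**Theorem 0 (Abouzaid).** *The family Floer functor $\mathcal F:D^\pi\mathrm{Fuk}(X)\to\mathcal D$ is faithful* [A17] *and full* [A21].

This is the best general result I know of towards the equivalence conjectured by Kontsevich and Soibelman [KS]. Equivalences have been proved for particular manifolds: standard tori (Abouzaid–Smith [AS]), special isogenous tori (Wu [W]), and symplectic bielliptic surfaces (Muñiz-Brea [MB], using Theorem 0).

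On the mirror side, Toën and Vaquié [TV] showed that a compact complex manifold is algebraisable if its derived category is smooth and proper. Montagnani [Mo] proved rigid analytic analogues.

### New results

The torus bundle $X_0=T^*Q/T^*_{\mathbb Z}Q$ acts on $X$ by fibrewise translation.

**Definition.** A *multisection* is a nonempty closed embedded Lagrangian $L\subset X$ such that $\pi|_L$ is a covering map. A section of $X_0$ is *positive* if it is locally $d\psi$, where $\psi$ has positive definite Hessian in affine coordinates. The fibration $\pi$ is *polarised* if $X$ has a multisection and $X_0$ has a positive section.

**Theorem A.** *The following are equivalent.*

* (a) *$\pi$ is polarised.*
* (b) *$\mathcal F:D^\pi\mathrm{Fuk}(X)\to\mathcal D$ is an equivalence.*
* (c) *$D^\pi\mathrm{Fuk}(X)$ is split-generated by at most $n+1$ embedded Lagrangian tori.*
* (d) *$D^\pi\mathrm{Fuk}(X)$ is split-generated by countably many branes.*
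* (e) *$Y$ is projective and $\alpha$ is torsion.*

*When they hold, $\omega$ is the Kähler form of a flat metric on $X$.*

**Theorem B.** *Suppose that $\pi$ is not polarised.*

1. *Let $S$ be any countable set of objects of $\mathcal D$. The set $\{p(y): y\in Y(\Lambda),\ \mathcal O_y\in\langle S\rangle\}$ is locally contained in countably many affine hyperplanes. Consequently a countable set of branes split-generates $F_q$ only for $q$ in a set of measure zero.*
2. *Over every $q\in Q$ there is a point $y$ whose skyscraper sheaf $\mathcal O_y$ is not in the essential image of $\mathcal F$.*

The implication (a)⇒(b) proves homological mirror symmetry in all dimensions and characteristics, including fibrations with no section. It follows the familiar strategy of generating by ample line bundles, as in [AS], and the extra work is to handle the gerbe with embedded branes.

The main novelty is the converse. Its key step, Proposition 4.1, shows that $Y$ is Moishezon as soon as one object split-generates *one generic point*. Unlike [TV], it needs no smoothness of the category.

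**Examples.**

* The Kodaira–Thurston manifold has $b_1=3$, so it is not Kähler. For both fibrations described in [A14], $\mathcal F$ is not an equivalence and the Fukaya category has no countable set of split-generators.
* Let $X=X_0$ and $Q=\mathbb R^n/\Gamma$, with $\Gamma$ a lattice of translations. Then $\mathcal F$ is an equivalence if and only if $H\Gamma\subset\mathbb Z^n$ for some positive definite symmetric matrix $H$. For $n\ge2$ these lattices form a dense set of measure zero.
* Take $\Gamma=\mathbb Z^n$ and add to $\omega$ the pullback of a constant 2-form $\beta$ on $Q$. Then $\mathcal F$ is an equivalence if and only if $\beta$ is rational.

**Scope.** As in [A17], branes carry no local systems. Theorem B(2), and hence (b)⇒(a), uses this. I do not decide whether a larger category, with local systems or bounding cochains, could be equivalent to $\mathcal D$ in the unpolarised case. By Theorem B(1), however, no enlargement to which $\mathcal F$ extends fully faithfully can then be countably split-generated.

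## 2. What we use about the functor

We use Theorem 0 and the following description of $\mathcal F$, from [A17, §§2.3, 2.5, 8.3] and [A21].

**The mirror.** Let $P\subset Q$ be a small integral affine polytope and $q\in P$. Then $Y_P=p^{-1}(P)$ is affinoid, with ring
$$\mathcal O_P=\Big\{\sum_{m\in\mathbb Z^n}c_mz_q^m:\ \operatorname{val}c_m+\langle m,x-q\rangle\to\infty\ \text{ for all }x\in P\Big\}.$$
The centre is changed by $z_q^m=T^{\langle m,q'-q\rangle}z_{q'}^m$. These rings are regular noetherian domains, and restriction maps between them are injective.

Let $\mathrm{Aff}$ be the sheaf of affine functions on $Q$ with integral slope. For $\ell\in\mathrm{Aff}$ put $z^\ell=T^{\ell(q)}z_q^{d\ell}$. Choose local Lagrangian sections with $\tau_i=\tau_j+df_{ij}$. Then $a_{ijk}=f_{ij}+f_{jk}-f_{ik}$ defines a class $[a]\in H^2(Q;\mathrm{Aff})$, and $\alpha_{ijk}=\pm z^{a_{ijk}}$. Whether one twists by $\alpha$ or $\alpha^{-1}$ is a convention that affects nothing below.

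**The Čech model.** One uses a finite cover by polytopes $P_i$ with centres $q_i$, indexed by a poset. We have $P_j\subset P_i$ for $i<j$, the interiors cover $Q$, and $Q$ is glued from the $P_i$ along these inclusions. In particular the poset is connected. Put $\mathcal O_i=\mathcal O_{P_i}$ and $z_i=z_{q_i}$.

An object $E$ of the Čech model consists of:

* bounded complexes $E(i)$ of finite free $\mathcal O_i$-modules;
* quasi-isomorphisms $E_{ij}:\mathcal O_j\otimes E(i)\to E(j)$;
* higher homotopies $E_I$ for the twisted cocycle condition, indexed by chains $I$.

The morphism complex is $\bigoplus_I\operatorname{Hom}(E(\min I),E'(\max I))[1-|I|]$. This dg category models a full triangulated subcategory of $\mathcal D$. That subcategory contains $E\oplus E[1]$ for every $E\in\mathcal D$, since this object has a finite free model on each affinoid.

**The objects $\mathcal F(L)$.** The functor is constructed on any finite set of branes, using a common cover. Up to isomorphism, $\mathcal F(L)$ does not depend on the auxiliary choices.

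One chooses small Hamiltonian diffeomorphisms $\phi_i$ such that $\phi_iL$ is transverse to all fibres over $P_i$. Then $\mathcal F(L)(i)$ is free on the sheets $x=\tau_i+dg_x$ of $\phi_iL$ over $P_i$. If $I$ is a chain from $i$ to $j$, the matrix entry of $\mathcal F(L)_I$ from $x$ to $x'$ has the form
$$T^cz_j^m\sum_u\pm T^{\mathcal E(u)}z_j^{[\partial u]}.\tag{2.1}$$
The differential is the case $I=\{i\}$. Here $c$ and $m$ depend only on $(I,x,x')$. The sum runs over rigid strips with one boundary on $F_{q_j}$ and the other on a Hamiltonian isotopy of $L$, and $\mathcal E(u)$ is the topological energy. If the isotopies are trivial and $x'$ is the restriction of $x$, then $m=d(f_{ij}+g_x-g_{x'})$.

We also use three standard facts of rigid geometry [FP, vdP]: Kiehl's finiteness theorem, GAGA, and the vanishing of coherent cohomology of $Y$ above degree $n$.

## 3. Polarised fibrations

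In this section $\pi$ is polarised, with positive section $s$.

Cheng and Yau [CY] proved that a closed affine manifold with a Hessian metric and a parallel volume form has a parallel Riemannian metric. Apply this to the orientation cover of $Q$ and use Bieberbach's theorem. We get $Q=\mathbb R^n/\Pi$, where $\Pi$ acts freely and its translation subgroup $\Gamma$ is a lattice of finite index.

On $\mathbb R^n$ write $s=d\psi$. The Hessian of $\psi$ is $\Gamma$-periodic, and its average $H$ is positive definite. Thus
$$\psi(x)=\tfrac12\langle Hx,x\rangle+\text{linear}+\text{periodic},\qquad \gamma^*d\psi-d\psi=H\gamma\in\mathbb Z^n\quad(\gamma\in\Gamma).\tag{3.1}$$

Let $L$ be a multisection with $r$ sheets. Define
$$\mu:X\to X_0,\qquad \mu(x)=\sum_{x'\in L\cap F_{\pi(x)}}(x-x').$$
Locally $\mu(\tau_i+\xi)=r\xi-dh_i$ for some function $h_i$. So $\mu$ is a covering, and it pulls the symplectic form of $X_0$ back to $r\omega$. A parallel metric on $Q$ makes $X_0$ flat Kähler. Hence $(X,\omega)$ is flat Kähler.

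**Lemma 3.1.** *There is a multisection $L_0$ which, as a cover of $Q$, is $\mathbb R^n/\Gamma'$ with $\Gamma'\subset2\Gamma$. Each translate $L_k=L_0+ks$, $k\in\mathbb Z$, admits the structure of a brane.*

*Proof.* Choose $N\geq 1$ with $N\mathbb Z^n\subset H(2\Gamma)$. Let $L_0$ be a component of the multisection $\{x:N\mu(x)=s(\pi(x))\}$. It covers a component of $\{\xi\in X_0:N\xi=s\}$. Over $\mathbb R^n$, the sheets of the latter are the graphs of $d\psi_m/N$, where $\psi_m=\psi+\langle m,\cdot\rangle$ and $m\in\mathbb Z^n$.

Suppose that $\gamma\in\Pi$ preserves such a sheet. Then $\gamma^*d\psi_m-d\psi_m\in N\mathbb Z^n$, so by (3.1) we have $\gamma^*d\psi_m=\gamma'^*d\psi_m$ for some $\gamma'\in2\Gamma$. The function $\psi_m$ is proper and strictly convex, so it has a unique critical point $x_m$. Therefore $\gamma^{-1}x_m=\gamma'^{-1}x_m$, and $\gamma=\gamma'$ by freeness. This proves the first claim.

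Each $L_k$ is an embedded Lagrangian torus. Since $\pi_2(X)=0$ and $\pi_1(L_k)$ injects into $\pi_1(X)$, we have $\pi_2(X,L_k)=0$. So $L_k$ bounds no nonconstant holomorphic disc. It is transverse to the fibres, so it can be graded. Finally, $\mathbb R^n/2\Gamma\to\mathbb R^n/\Gamma$ kills mod 2 cohomology in positive degrees. Thus $\pi^*w|_{L_k}=0=w_2(L_k)$. ∎

Let $\nu:Y'\to Y$ be the pullback of the covering $L_0\to Q$. Then $Y'=(\mathbb G_m^n)^{\rm an}/T^{\Gamma'}$ is an analytic torus. Write $s=d\psi_i$ on $P_i$, and let $\mathcal A$ be the line bundle on $Y'$ with transition functions $z^{\psi_i-\psi_j}$.

By (3.1), the factors of automorphy of $\mathcal A$ are constants times $z^{\pm H\gamma}$, with one fixed sign. The non-archimedean Riemann criterion [BL, §2] says that a line bundle on a proper analytic torus is ample exactly when the associated symmetric form on the period lattice is positive definite. So $Y'$ is an abelian variety, and one of $\mathcal A^{\pm1}$ is ample. Call it $\mathcal B$.

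The same argument applies with $\Gamma$ in place of $\Gamma'$. Hence $Y$ is a free finite quotient of an abelian variety, and is projective by GAGA.

**Lemma 3.2.** *For suitable gradings, $\mathcal F(L_k)\cong\nu_*M_k$. Here $M_k$ is a $\nu^*\alpha$-twisted line bundle, and $M_k\cong M_0\otimes\mathcal A^k\otimes N_k$ with $N_k\in\operatorname{Pic}^0(Y')$.*

*Proof.* Since $L_k$ is transverse to all fibres, we may take all Hamiltonian isotopies in (2.1) to be trivial. In the universal cover $T^*\mathbb R^n$, a lift of $L_k$ and a lift of a fibre are contractible and meet in one point. So every strip has zero area and is constant.

Therefore $\mathcal F(L_k)$ is a twisted vector bundle. Its transition map sends a sheet $x$ to its restriction $x'$, multiplied by a nonzero constant times $z^{f_{ij}+g_x-g_{x'}}$. This says that $\mathcal F(L_k)=\nu_*M_k$.

Passing from $L_0$ to $L_k$ replaces $g_x$ by $g_x+k\psi_i$. So $M_k\otimes M_0^{-1}\otimes\mathcal A^{-k}$ has constant transition functions. It comes from a character $\Gamma'\to\Lambda^*$, and so lies in $\operatorname{Pic}^0(Y')$. ∎

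The determinant of $\mathcal F(L_0)$ trivialises a power of $\alpha$. Thus (a) implies (e).

**Proposition 3.3.** *There are integers $k_0,\dots,k_n$ such that $\mathcal F(L_{k_0}),\dots,\mathcal F(L_{k_n})$ split-generate $\mathcal D$.*

*Proof.* *Step 1: splitting.* Consider an exact sequence of twisted coherent sheaves
$$0\to\mathcal K\to\mathcal E_m\to\dots\to\mathcal E_0\to\mathcal S\to0.$$
If $\operatorname{Ext}^{m+1}(\mathcal S,\mathcal K)=0$, then $\mathcal S$ is a summand of the complex $\mathcal E_\bullet$. By the local-to-global spectral sequence, this vanishing holds for $m=2n$. It also holds for $m=n$ if $\mathcal S$ is locally free.

*Step 2: $\mathcal D$ has a locally free split-generator.* By [O, Theorem 4], the sum $\mathcal V'$ of $n+1$ consecutive powers of a very ample line bundle split-generates $D^b\mathrm{Coh}(Y')$. Put $\mathcal V=\nu_*(M_0\otimes\mathcal V')$. By GAGA, $\langle\mathcal V\rangle$ contains the pushforward of every $\nu^*\alpha$-twisted coherent sheaf.

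Summing over sheets gives a surjection $\nu_*\nu^*\mathcal S\to\mathcal S$. Hence every twisted coherent sheaf $\mathcal S$ has a left resolution by such pushforwards. Step 1 gives $\mathcal S\in\langle\mathcal V\rangle$, so $\langle\mathcal V\rangle=\mathcal D$.

*Step 3: every $\mathcal S$ is a quotient of some $\mathcal F(L_k)^{\oplus b}$.* For large $l$, the sheaf $\nu^*\mathcal S\otimes M_0^{-1}\otimes\mathcal B^{l-2}$ is globally generated. On an abelian variety, $\mathcal B^2\otimes N$ is globally generated for every $N\in\operatorname{Pic}^0$. Choose $k$ with $\mathcal A^{-k}=\mathcal B^l$. Then $\nu^*\mathcal S\otimes M_k^{-1}$ is globally generated. Push the resulting surjection $M_k^{\oplus b}\to\nu^*\mathcal S$ forward, and sum over sheets.

Now apply Step 3 successively $n+1$ times to resolve $\mathcal V$, and conclude by Step 1. ∎

By Theorem 0, Proposition 3.3 shows that (a) implies (b) and (c).

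## 4. Generating a generic point gives meromorphic functions

We no longer assume that $\pi$ is polarised.

For a subgroup $G\subset\mathbb R$, let $\Lambda_G\subset\Lambda$ be the closed subfield of series with exponents in $G$. Let $\mathcal O_i^G\subset\mathcal O_i$ consist of the series in $z_i$ with coefficients in $\Lambda_G$.

An object $E$ of the Čech model is *defined over $G$* if:

* $G$ contains the coordinates of $q_j-q_i$ for all $i<j$;
* the $\alpha_{ijk}$, and all matrix entries of $E$ in some bases, have coefficients in $\Lambda_G$.

Every object is defined over some countable $G$.

A point $y\in Y(\Lambda)$ is *$G$-generic* if, for some $i$ with $p(y)\in P_i$, evaluation at $y$ is injective on $\mathcal O_i^G$.

**Proposition 4.1.** *Suppose that $E$ is defined over $G$, that $y$ is $G$-generic, and that $\mathcal O_y\in\langle E\rangle$. Then $Y$ has $n$ meromorphic functions that are algebraically independent over $\Lambda$.*

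*Proof.* Put $R_i=\mathcal O_i^G\otimes_{\Lambda_G}\Lambda$. It is essential that this tensor product is *not* completed.

The definition of the Čech model makes sense over the systems of rings $(\mathcal O_i^G)$ and $(R_i)$, and gives dg categories with shifts and cones. The matrices of $E$ define objects $E^G$ and $E^R$ in them. To see this, note that the cone of $E_{ij}$ over $\mathcal O_j^G$ is a direct summand of its cone over $\mathcal O_j$. It is therefore acyclic, hence contractible, and it stays contractible over $R_j$.

*Step 1: the map $\operatorname{End}(E^R)=\operatorname{End}(E^G)\otimes_{\Lambda_G}\Lambda\to\operatorname{End}(E)$ is a quasi-isomorphism.*

Choose representatives $\lambda$ for $\mathbb R/G$. Sorting exponents writes each element of $\operatorname{End}(E)$ uniquely as a convergent sum $\sum_\lambda T^\lambda e_\lambda$, with $e_\lambda\in\operatorname{End}(E^G)$. The differential acts termwise. Taking components shows that the map on cohomology is injective.

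By Kiehl's theorem, $H^*\operatorname{End}(E)$ is finite-dimensional. By the open mapping theorem the boundaries are then closed, so this cohomology is Hausdorff. Truncating the sums shows that our map has dense image in it. The map is therefore onto.

*Step 2: descent.* There is an object $\mathcal O_y\oplus C'$ built from $E$ by finitely many shifts and cones. The cone of its endomorphism $0\oplus\mathrm{id}$ is $\mathcal O_y\oplus\mathcal O_y[1]$, an observation I take from [Th]. By Step 1, base change is fully faithful on the triangulated hull of $E^R$. So there is an object $C$ over $(R_i)$ whose base change to $(\mathcal O_i)$ is isomorphic to $\mathcal O_y\oplus\mathcal O_y[1]$.

*Step 3: an ideal.* For a bounded complex $M$ of finite free modules over a commutative ring, put
$$\rho=\sum_{t\ge0}(-1)^t\operatorname{rk}M^t.$$
Let $J(M)$ be the ideal of $\rho\times\rho$ minors of $M^{-1}\to M^0$, taken to be the unit ideal if $\rho\le0$. This is a variant of the cohomology jump ideals of [BW], and it commutes with base change.

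The ideal $J(M)$ is unchanged by adding a two-term contractible complex. Over a local ring every such $M$ is the sum of a minimal complex, unique up to isomorphism, and two-term contractible ones. Since equality of ideals is a local property, $J(M)$ is invariant under quasi-isomorphism.

Over the local ring of $Y$ at $y$, the Koszul resolution gives
$$J(\mathcal O_y\oplus\mathcal O_y[1])=\mathfrak m_y.\tag{4.1}$$

Let $K_i=\operatorname{Frac}\mathcal O_i^G$, and let $J_i\subset K_i\otimes_{\Lambda_G}\Lambda$ be the ideal generated by $J(C(i))$. The transition maps of $C$ are quasi-isomorphisms, so
$$J_j=K_j\otimes_{K_i}J_i\qquad(i<j).\tag{4.2}$$

*Step 4: these ideals are spanned by global meromorphic functions.* We use Weil's construction of a field of definition. Choose an algebraic basis $(e_\beta)_{\beta\in B}$ of $\Lambda$ over $\Lambda_G$. For one index $i$, choose $B'\subset B$ giving a $K_i$-basis of $(K_i\otimes\Lambda)/J_i$. By (4.2) and connectedness of the poset, the same $B'$ works for every $i$.

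For $\beta\notin B'$ there are then unique coefficients $f^{(i)}_{\beta\beta'}\in K_i$, almost all zero, such that
$$g_\beta^{(i)}=1\otimes e_\beta-\sum_{\beta'\in B'}f^{(i)}_{\beta\beta'}\otimes e_{\beta'}\in J_i.$$
These elements span $J_i$ over $K_i$. By uniqueness, $g_\beta^{(i)}$ restricts to $g_\beta^{(j)}$ for $i<j$. Their images under the multiplication maps $K_i\otimes\Lambda\to\operatorname{Frac}\mathcal O_i$ therefore glue to meromorphic functions $g_\beta$ on $Y$.

*Step 5: conclusion.* Take $i$ such that evaluation at $y$ is injective on $\mathcal O_i^G$. Then $K_i\otimes\Lambda$ maps into the localisation of $\mathcal O_i$ at $y$. By (4.1), the $g_\beta$ generate its maximal ideal. So $n$ of them form a regular system of parameters. The completed local ring is the power series ring over $\Lambda$ in these $n$ functions, so they are algebraically independent. ∎

## 5. From the mirror back to the fibration

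For $0\ne f=\sum c_mz_q^m\in\mathcal O_P$, define
$$\log|f|(x)=\max_m\big(-\operatorname{val}c_m-\langle m,x-q\rangle\big),\qquad x\in P.$$
This function is convex, piecewise integral affine, and independent of $q$. It satisfies $\log|fg|=\log|f|+\log|g|$ and $\log|z^\ell|=-\ell$. If $f$ is a unit, then $\log|f|$ is both convex and concave, so it is a section of $\mathrm{Aff}$ on the interior of $P$.

Call $m$ a *leading exponent* of $f$ at $q$ if $\operatorname{val}c_m$ is minimal. In that case
$$\log|f|(x)\ge\log|f|(q)-\langle m,x-q\rangle.\tag{5.1}$$

**Lemma 5.1.** *A line bundle on $Y_P$ is trivial over a sufficiently small polytopal neighbourhood of any interior point $q\in P$.*

*Proof.* The ring $A_n=\mathcal O_{\{q\}}=\Lambda\langle z_1^{\pm1},\dots,z_n^{\pm1}\rangle$ is factorial (compare [vdP]). Indeed, after a monomial change of variables, the leading exponents of a given $f\ne0$ have distinct last coordinates. Weierstrass preparation writes $f$ as a unit times a monic polynomial $g\in A_{n-1}[z_n]$, with $A_n/(g)=A_{n-1}[z_n]/(g)$. Induction and Gauss's lemma then factor $f$ into primes.

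So the bundle has a generator over $A_n$. Laurent polynomials are dense in $A_n$, so we may take this generator to be the restriction of a section over $Y_P$. The vanishing ideal $I\subset\mathcal O_P$ of that section generates $A_n$. By density again, some $h\in I$ has $|h-1|<1$ over $q$. The same inequality holds over a neighbourhood of $q$, and $h$ is a unit there. ∎

**Proposition 5.2.** *If there is an $\alpha^r$-twisted line bundle for some $r\ge1$, then $X$ has a multisection.*

*Proof.* Trivialise the bundle over a fine cover of $Q$, using Lemma 5.1. Applying $\log|\cdot|$ to the twisted cocycle identity gives $r[a]=0$ in $H^2(Q;\mathrm{Aff})$.

Thus, on a fine cover, $rf_{ij}-b_{ij}$ is a cocycle of smooth functions for some $b_{ij}\in\mathrm{Aff}$. Write it as $h_j-h_i$. The sets
$$\{\tau_i+\xi:\ r\xi\equiv dh_i \bmod T^*_{\mathbb Z}Q\}$$
agree on overlaps and form a multisection. ∎

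**Proposition 5.3.** *If $Y$ has $n$ algebraically independent meromorphic functions, then $X_0$ has a positive section.*

*Proof.* The ideal of common denominators of these functions is invertible, because $Y$ is locally factorial. So the functions are ratios $s_t/s_0$ of sections $s_0,\dots,s_n$ of a line bundle $\mathcal L$. Hence
$$\dim H^0(Y,\mathcal L^d)\ge\binom{n+d}{n}.\tag{5.2}$$

Trivialise $\mathcal L$ over finitely many polytopes $P_b$ whose interiors cover $Q$. A nonzero section $\sigma$ of $\mathcal L^d$ gives convex functions $\log|\sigma_b|$. Their differences on overlaps are $d$ times sections of $\mathrm{Aff}$ that do not depend on $\sigma$ or $d$.

*Step 1: the oscillation of $\log|\sigma_b|$ is $O(d)$, uniformly in $\sigma$.*

The functions $\frac1d\log|\sigma_b|-\log|s_{0,b}|$ glue to a continuous function $u$ on $Q$. Scale $\sigma$ so that $\max u=0$. Let $C_0$ bound the absolute values of all the functions $\log|s_{0,b}|$.

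Cover $Q$ by finitely many coordinate balls, each with its concentric triple inside some $P_b$. If $x,x'$ lie in one ball, convexity on the segment from $x'$ to $2x-x'$ gives
$$u(x')\ge2u(x)-4C_0.$$
Start at a maximum of $u$ and follow chains of overlapping balls. This bounds $u$ from below independently of $\sigma$ and $d$, and proves the claim.

*Step 2: a convex function with a vertex at any given point.* This is a tropical form of Siegel's counting argument.

Fix $q$ in the interior of $P_b$. Let $S_d\subset\mathbb Z^n$ be the set of all leading exponents at $q$ of nonzero sections of $\mathcal L^d$. By Step 1 and (5.1), $S_d$ lies in a cube of side $O(d)$.

Taking the coefficients indexed by $S_d$ is injective on $H^0(Y,\mathcal L^d)$, since every nonzero section has a leading exponent. So (5.2) gives $|S_d|\ge d^n/n!$. An affine hyperplane contains only $O(d^{n-1})$ lattice points of the cube. Hence, for large $d$, there are sections $\sigma^0,\dots,\sigma^n$ with affinely independent leading exponents $m_0,\dots,m_n$.

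Scale them so that $\log|\sigma_b^t|(q)=0$. The local functions $\max_t\log|\sigma^t_{b'}|$ define a convex global section $\psi^q$ of $C^0/\mathrm{Aff}$. In the chart $P_b$ we have $\psi^q(q)=0$, and (5.1) gives
$$\psi^q(x)\ge l(x)+c|x-q|$$
for some $c>0$. Here $l(x)=-\langle\bar m,x-q\rangle$, where $\bar m$ is the barycentre of the $m_t$.

*Step 3: strong convexity.* On a small ball $|x-q|<\rho$, replace $\psi^q$ by
$$\max\big(\psi^q,\ l+\varepsilon(1+|x-q|^2)\big),\qquad 0<\varepsilon(1+\rho^2)<c\rho/2.$$
This changes nothing for $|x-q|\ge\rho/2$ and preserves convexity. It makes $\psi^q$ a strictly convex quadratic near $q$.

By compactness, a finite sum of these sections is a section $\psi$ of $C^0/\mathrm{Aff}$ which is strongly convex everywhere. That is, locally $\psi-c'|x|^2$ is convex for some $c'>0$.

*Step 4: smoothing.* We use Richberg's method [D, Ch. I, §5.E]. Choose finitely many coordinate balls $U'_t\Subset U_t$, with closures inside affine charts, such that the $U'_t$ cover $Q$. Choose smooth cutoffs $0\le\chi_t\le1$, supported in $U_t$ and equal to $1$ on $U'_t$. On $U_t$ put
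$$\psi_t=\psi*\kappa_\delta+\varepsilon\chi_t,$$
where $\kappa_\delta$ is an even mollifier. Convolution with it preserves affine functions. First choose $\varepsilon$ so small that all $\psi_t$ have positive definite Hessian for all small $\delta$. Then choose $\delta$ so that $|\psi*\kappa_\delta-\psi|<\varepsilon/4$.

At a point $x$, take the regularised maximum, of width $\varepsilon/8$, of those $\psi_t$ with $x\in U_t$. The regularised maximum is smooth, convex and nondecreasing. It commutes with adding the same number to all arguments. It also ignores any argument that is at least $\varepsilon/4$ below the largest.

Near $\partial U_t$ we have $\psi_t<\psi+\varepsilon/4$, while some other $\psi_{t'}$ exceeds $\psi+3\varepsilon/4$. So the result is a global section of $C^\infty/\mathrm{Aff}$. Its Hessian is at least a convex combination of the Hessians of the $\psi_t$, so it is positive definite. Its differential is the required positive section. ∎

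**Corollary 5.4.** *If $E$ is defined over $G$, $y$ is $G$-generic, and $\mathcal O_y\in\langle E\rangle$, then $\pi$ is polarised.*

*Proof.* Propositions 4.1 and 5.3 give a positive section.

The derived fibre of $E$ at $y$ is nonzero, since $\mathcal O_y\in\langle E\rangle$. By genericity, this fibre is obtained from $E^G(i)\otimes K_i$ by a field extension. So $E(i)\otimes\operatorname{Frac}\mathcal O_i$ is not acyclic, and some cohomology sheaf $\mathcal S$ of $E$ has rank $r>0$. Since $Y$ is smooth and connected, $(\bigwedge^r\mathcal S)^{\vee\vee}$ is an $\alpha^r$-twisted line bundle. Proposition 5.2 gives a multisection. ∎

## 6. Proofs of the theorems

**Lemma 6.1.** *$\mathcal F(F_q)$ is a shift of $\mathcal O_y$ for some $y\in Y(\Lambda)$ over $q$.*

*Proof.* Use small perturbations and a fine cover. Then $\mathcal F(F_q)$ is supported in $Y_P$, for any prescribed polytopal neighbourhood $P$ of $q$. Its support is both proper and affinoid, hence finite, and it lies over $q$. By Theorem 0, its self-Ext algebra is $H^*(F_q;\Lambda)$. So the support is a single point.

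Any two nonzero finite-length modules over a local ring admit a nonzero map between them. As there are no negative self-Exts, the highest and lowest cohomology sheaves of $\mathcal F(F_q)$ must lie in the same degree. Finally, a finite-length module with endomorphism ring $\Lambda$ is the residue field of a $\Lambda$-point. ∎

**Proof of Theorem B(1).** The set $S$ has countably many finite subsets. Each of them lies in $\langle E\rangle$ for an object $E$ of a Čech model, defined over a countable group $G$. So it suffices to treat one such $E$.

Suppose that $\mathcal O_y\in\langle E\rangle$ and $q=p(y)\in P_i$. If $\langle m,q-q_i\rangle\notin G$ for all nonzero $m\in\mathbb Z^n$, then the nonzero terms of any series in $\mathcal O_i^G$ have distinct valuations at $y$. Then $y$ is $G$-generic, contradicting Corollary 5.4.

So $q$ lies on one of the countably many hyperplanes $\langle m,q-q_i\rangle=g$, with $m\neq0$ and $g\in G$. The statement about branes follows from Lemma 6.1. ∎

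**Lemma 6.2.** *For every brane $L$, the object $\mathcal F(L)$ is defined over a finitely generated group.*

*Proof.* The cover, the cocycle $\alpha$ and the prefactors in (2.1) involve finitely many exponents. It remains to treat the energies $\mathcal E(u)$, for each of the finitely many triples $(I,x,x')$.

For a fixed triple, the paths of Hamiltonian diffeomorphisms that define the moving boundary condition have the same endpoints. They lie in a contractible neighbourhood of the identity [A17, §5]. Use a contraction to undo the isotopy. This turns $u$ into a smooth strip $\tilde u$ with boundary on $F_{q_j}$ and $L$, and with ends on two fixed paths. By Stokes' theorem, the topological energy [A17, §8.2] equals $\int\tilde u^*\omega$ plus a constant depending only on the ends.

Two such strips glue to a cylinder with one boundary on $F_{q_j}$ and one on $L$. So their energies differ by a period of $\omega$ on the second relative homology group of the map $F_{q_j}\sqcup L\to X$. That group is finitely generated. ∎

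**Proof of Theorem B(2).** Choose positive reals $\lambda_{t,l}$, for $1\le t\le n$ and $l\ge1$, which are linearly independent over $\mathbb Q$ and increase to $\infty$ with $l$. In coordinates centred at $q$, define $y$ by
$$y_t=1+\sum_{l\ge1}T^{\lambda_{t,l}}.$$

We claim that, for every finitely generated $G$, no nonzero $f\in\Lambda_G\langle z_q^{\pm1}\rangle$ vanishes at $y$.

Since $G\otimes\mathbb Q$ is finite-dimensional, there is $l_0$ such that $\lambda_{1,l_0},\dots,\lambda_{n,l_0}$ are linearly independent modulo
$$G'=G+\sum_{t,\ l<l_0}\mathbb Z\lambda_{t,l}.$$
Write $y=y^0+\epsilon$, where $\epsilon_t=\sum_{l\ge l_0}T^{\lambda_{t,l}}$. Taylor expansion at $y^0$ gives a convergent series
$$f(y)=\sum_{e\in\mathbb N^n}c_e\epsilon^e,\qquad c_e\in\Lambda_{G'}.$$
The $c_e$ are not all zero, because a noetherian domain injects into its completion at a maximal ideal. The valuation of a nonzero term lies in $G'+\sum_te_t\lambda_{t,l_0}$. These cosets are distinct for distinct $e$. So $f(y)\ne0$, which proves the claim.

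Now suppose that $\mathcal O_y$ lies in the essential image of $\mathcal F$. Then $\mathcal O_y\in\langle E\rangle$, where $E$ is a finite sum of objects $\mathcal F(L)$. By Lemma 6.2, $E$ is defined over a finitely generated $G$. Choose $i$ with $q\in P_i$, and add the coordinates of $q-q_i$ to $G$. Then $\mathcal O_i^G\subset\Lambda_G\langle z_q^{\pm1}\rangle$, so $y$ is $G$-generic. This contradicts Corollary 5.4. ∎

**Proof of Theorem A.** Section 3 shows that (a) implies (b), (c), (e) and the existence of the flat Kähler metric. Clearly (c) implies (d). Theorem B(1) shows that (d) implies (a), and Theorem B(2) shows that (b) implies (a). Finally, (e) implies (a) by Propositions 5.2 and 5.3. ∎
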